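\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=black]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\title{Generic regularity for viscosity solutions of the $\sigma_k$ equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

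\begin{document}

\begin{abstract}
We prove that singular solutions of the $k$-Hessian equation $\sigma_k(D^2u)=f>0$ are not generic when $3\le k\le n-1$. For arbitrary continuous boundary data, almost every perturbation in a fixed finite-dimensional analytic family gives a classical solution. A purely interior Hessian estimate holds on average over the family. Both statements fail for the Monge--Amp\`ere equation.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Dirichlet problem
\begin{equation}\label{eq:main}
 \sigma_k(D^2u)=f>0\quad\text{in }\Omega,\qquad u=\psi\quad\text{on }\partial\Omega,
\end{equation}
where $k\ge3$ and $\Omega\subset\R^n$ is a bounded, smooth, uniformly $(k-1)$-convex domain, such as a ball. For continuous $\psi$ there is a unique $k$-convex viscosity solution. It need not be classical, even if $f$ is analytic. The examples of Pogorelov \cite{Pog} and Urbas \cite{Ur90} behave like
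\[
 |y|^{2-2/k},\qquad x=(y,z)\in\R^{k-1}\times\R^{n-k+1}.
\]
Interior regularity theorems for $k\ge3$ therefore carry a hypothesis on the solution. For instance, Chen, Liu and Zhou \cite{CLZ} treat $k=3$ and Lipschitz $f$, assuming that $u$ is convex and that its contact sets with supporting planes have dimension at most $n-3$. We show that for $k<n$ and generic boundary data, no hypothesis on the solution is needed.

Let $\cP_N$ be the space of polynomials on $\R^n$ of degree at most $N$. We equip
\[
 \cO_N=\{(P,Q)\in\cP_{N+1}\times\cP_N:\ Q>0\text{ on }\ol\Omega\}
\]
with Lebesgue measure. Given $\varphi\in C(\partial\Omega)$, let $u_{P,Q}$ be the solution of \eqref{eq:main} with the boundary data
\[
 \psi_{P,Q}=\frac{\varphi+P}{Q}.
\]
Pairs near $(0,1)$ give small perturbations of $\varphi$. These perturbations are exactly as rough as $\varphi$ itself. Our first result is generic regularity.

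\begin{theorem}\label{thm:main}
Let $3\le k\le n-1$, $\varphi\in C(\partial\Omega)$ and $N\ge(6n+4)^2$. There is a set $\mathcal Z\subset\cO_N$ of measure zero such that, for every $(P,Q)\in\cO_N\setminus\mathcal Z$ and every positive $f\in C^{1,1}(\ol\Omega)$, we have $u_{P,Q}\in C^2(\Omega)$. If $f$ is also smooth, then $u_{P,Q}\in C^\infty(\Omega)$. The Hausdorff codimension of $\mathcal Z$ is at least $\frac13\lfloor\sqrt N\rfloor-2n-1$.
\end{theorem}

The examples above rule out an interior Hessian bound in terms of $\sup|\psi|$. Our second result shows that such a bound does hold on average.

\begin{theorem}\label{thm:estimate}
Let $3\le k\le n-1$, $f\equiv1$, $q\ge1$ and $N\ge N_0(n,q)$. For all compact sets $K\subset\Omega$ and $\cU\subset\cO_N$, and all $\varphi\in C(\partial\Omega)$,
\[
 \int_{\cU}\Bigl[\log\Bigl(2+\sup_K|D^2u_{P,Q}|\Bigr)\Bigr]^q\,dP\,dQ\le C,
\]
where $C$ depends only on $n,k,q,N,\Omega,K,\cU$ and an upper bound for $\sup|\varphi|$.
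\end{theorem}

Generic regularity also holds in the sense of category, in spaces in which smooth data are not dense.

\begin{corollary}\label{cor:baire}
Let $3\le k\le n-1$, and let $X$ be $C^{0,\beta}(\partial\Omega)$ or $C^{1,\beta}(\partial\Omega)$ with $0<\beta\le1$. For all $\psi$ in a dense $G_\delta$ subset of $X$, and all positive $f\in C^\infty(\ol\Omega)$, the solution of \eqref{eq:main} is smooth in $\Omega$.
\end{corollary}

\begin{remark}
All three statements are false for $k=n$, because the data with singular solutions then contain an open subset of $C^{0,1}(\partial B_1)$. For $k<n$, the logarithm in Theorem \ref{thm:estimate} cannot be replaced by any positive power. Both facts are proved in Proposition \ref{prop:example}. We do not know whether additive perturbations alone, with $Q\equiv1$, suffice in Theorem \ref{thm:main}. The regularity of $f$ is used only in Lemma \ref{lem:pogorelov}.
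\end{remark}

For smooth data, \eqref{eq:main} was solved by Caffarelli, Nirenberg and Spruck \cite{CNS}. Chou and Wang \cite{CW} proved a Pogorelov-type estimate in the presence of an admissible upper barrier. Mooney \cite{Mo} constructed such barriers for convex solutions when $k=2$, and \cite{CLZ} follows this approach. Urbas \cite{Ur01} derived Hessian bounds from $W^{2,p}$ bounds. Recently, Lyu \cite{Lyu} proved $C^{2,\alpha}$ regularity for H\"older $f$ under the sharp assumption that $u\in W^{2,k(k-1)/2}$, or that $u\in C^{1,\beta}$ with $\beta>1-2/k$. Jin, Liu and Zhang \cite{JLZ} characterized regularity by the rate of convergence of the mollifications of $u$.

When $k=2$, every solution is regular. This is due to Warren and Yuan \cite{WY} for $n=3$, to Shankar and Yuan \cite{SY} for $n=4$, and to Li and Wu \cite{LW} in general; see also \cite{CZZ}. Generic regularity is known for some other problems with singular solutions, such as the Plateau problem in certain dimensions \cite{HS,CMS} and the obstacle problem \cite{FRS}. Those proofs use ordered families of solutions, which play no role here. For the Monge--Amp\`ere equation with point masses, Mooney and Rakshit \cite{MR} showed that singularities can persist under perturbation.

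The proof has two parts. As in \cite{LW}, we study the difference $v$ of two solutions with the same boundary data and different constant right-hand sides. By \cite{CW}, it suffices to bound $v$ from below. We first show that if $v$ is very small at some point, then $\psi$ is nearly affine with respect to a harmonic measure of the linearized operator. The tools are a new inequality on the G\aa rding cone and an average of the blow-ups of the solution over many scales. We then compare two nearly affine perturbations of the same $\varphi$. The rough function $\varphi$ cancels, and a finite-dimensional inequality remains. For $k<n$ the harmonic measures and their limits have infinite support, and this forces the inequality to hold on only a small set of parameters.

Section \ref{sec:green} contains the first part and Section \ref{sec:measure} the second. Section \ref{sec:regularity} proves the main results and gives the examples. The algebraic inequality is proved in Appendix \ref{app}.

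We write $B_r=B_r(0)$ and $A:M=\tr(AM)$. The letters $C$ and $c$ stand for positive constants whose values may vary.

\section{Green measure approach}\label{sec:green}

In this section $3\le k\le n$. Let $\Gamma_k$ be the cone of symmetric matrices with $\sigma_1,\dots,\sigma_k>0$. We use the following standard facts \cite{CNS,Wang}. The cone $\Gamma_k$ is convex, it is a component of $\{\sigma_k>0\}$, and it is preserved by adding nonnegative matrices. The function $\sigma_k^{1/k}$ is concave on it. If $M\in\Gamma_k$, then $D\sigma_k(M)>0$, $|M|\le\tr M$, and the restriction of $M$ to any hyperplane lies in $\Gamma_{k-1}$. A $C^2$ function is \emph{admissible} if its Hessian lies in $\Gamma_k$. A continuous function is \emph{$k$-convex} if its Hessian lies in $\ol\Gamma_k$ in the viscosity sense.

Set
\[
 \cA=\{A=A^T:\ \tr A=1,\ \ A:M\ge0\text{ for all }M\in\Gamma_k\}.
\]
Every $A\in\cA$ satisfies $0\le A\le I$. Let $M\in\Gamma_k$ and $\xi\ne0$. The function $t\mapsto\sigma_k(M-t\xi\otimes\xi)$ is affine, and $M-t\xi\otimes\xi$ stays in $\ol\Gamma_k$ until this function vanishes. Pairing with $A$ at that value of $t$, and then taking the trace, we obtain
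\begin{equation}\label{eq:dual}
 \sigma_k(M)\,A\le (A:M)\,D\sigma_k(M),\qquad A:M\ge\frac{\sigma_k(M)}{n\,\sigma_{k-1}(M)} .
\end{equation}

For $M\ge0$, the Cauchy--Schwarz inequality gives $|A^{1/2}Me|^2\le(Me\cdot e)(A:M)$. The next lemma extends this to all of $\Gamma_k$ when $A$ is nearly degenerate. Let $b(M)=\max\{0,-\lambda_{\min}(M)\}$.

\begin{lemma}\label{lem:algebra}
Let $M\in\Gamma_k$ and $A\in\cA$. Suppose that $e,\nu$ are unit vectors, $\Lambda>0$, and $Me\cdot e+2b(M)\le(e\cdot\nu)^2\Lambda$. Then
\[
 b(M)^2+|A^{1/2}Me|^2\le C(n)\,\Lambda\,\bigl(A:M+\Lambda\,A\nu\cdot\nu\bigr).
\]
\end{lemma}

\subsection{Separation and flat boundary data}

If $\psi$ is smooth and $f\in C^\infty(\ol\Omega)$ is positive, then \eqref{eq:main} has a unique admissible solution in $C^\infty(\ol\Omega)$ \cite{CNS}. Let $\rho\le0$ be the solution for $f=1$ and $\psi=0$. Concavity and the comparison principle give
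\begin{equation}\label{eq:stability}
 |u_1-u_2|\le\sup|\psi_1-\psi_2|+|\rho|\,\sup\bigl|f_1^{1/k}-f_2^{1/k}\bigr|.
\end{equation}
For continuous data the viscosity solution is the uniform limit of such smooth solutions, and \eqref{eq:stability} remains valid. The interior gradient estimate \cite[Theorem 3.1]{Tr}, \cite[Theorem 3.2]{CW} bounds $|Du(x)|$ in terms of $\sup|u|$, $\|f^{1/k}\|_{C^{0,1}}$ and $\dist(x,\partial\Omega)$. For constant $f$ it reads
\begin{equation}\label{eq:gradient}
 |Du(x)|\le C(n)\,\frac{\sup|u|}{\dist(x,\partial\Omega)} .
\end{equation}

Fix $s>0$, $M_0>0$ and a compact set $K\subset\Omega$. In this section constants may depend on $n,k,\Omega,K,s,M_0$. Let $r_0=\frac13\dist(K,\partial\Omega)$, and let $K_1$ and $K_2$ be the closed neighborhoods of $K$ of radii $r_0$ and $2r_0$. For $\psi\in C(\partial\Omega)$ with $|\psi|\le M_0$, let $w=w_\psi$ and $\underline w$ be the solutions of
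\[
 \sigma_k(D^2w)=s^k,\qquad \sigma_k(D^2\underline w)=(2s)^k,\qquad w=\underline w=\psi\ \text{ on }\partial\Omega,
\]
and put
\[
 v=v_\psi=w-\underline w\ge0 .
\]
By \eqref{eq:stability} and \eqref{eq:gradient}, $|w|\le C$, and $w$ is Lipschitz on $K_2$ with a constant $C_0$ independent of $\psi$.

A probability measure $\omega$ on $\partial\Omega$ is a \emph{Jensen measure} for $x\in\Omega$ if $\phi(x)\le\int\phi\,d\omega$ for every $\phi\in C(\ol\Omega)$ that is $k$-convex in $\Omega$. The pairs $(x,\omega)$ of this kind with $x\in K_1$ form a compact set, where measures carry the weak topology.

We call $\psi$ \emph{$\delta$-flat} if there are a point $x\in K_1$, a Jensen measure $\omega$ for $x$, and an affine function $\ell$ with $|D\ell|\le C_0$, such that for all $g\in C^2(\ol\Omega)$
\begin{equation}\label{eq:flat}
 |w_\psi(x)-\ell(x)|\le\delta,\qquad \Bigl|\int g\,(\psi-\ell)\,d\omega\Bigr|\le\delta\,\|g\|_{C^2(\ol\Omega)} .
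\end{equation}
By compactness, a uniform limit of $\delta$-flat functions is $\delta$-flat. By \eqref{eq:stability}, if $\psi$ is $\delta$-flat and $|\psi'-\psi|\le\delta'$, then $\psi'$ is $(\delta+\delta')$-flat.

\begin{proposition}\label{prop:flat}
There are constants $\theta=\theta(n)>0$, $C$ and $T_0$ such that, if $T\ge T_0$ and $\min_Kv_\psi<e^{-2T^2}$, then $\psi$ is $CT^{-\theta}$-flat.
\end{proposition}

The rest of the section proves this proposition. By approximation we may assume that $\psi$ is smooth.

\subsection{Estimates against the Green measure}

Put
\[
 A(x)=\frac{D\sigma_k(D^2w(x))}{\tr D\sigma_k(D^2w(x))},\qquad L=A(x):D^2 .
\]
Concavity and homogeneity of $\sigma_k^{1/k}$ give $A(x)\in\cA$ and $L\underline w\ge2Lw$. Hence
\begin{equation}\label{eq:Lv}
 Lv\le-Lw<0 .
\end{equation}
Let $a(x)$ be the smallest eigenvalue of $A(x)$, and let $\nu(x)$ be a measurable choice of unit eigenvector for it.

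The operator $L$ is elliptic and has smooth coefficients on $\ol\Omega$. So for a smooth domain $D\subset\Omega$ and $x\in D$, there are a Green measure $G^D_x\ge0$ on $D$ and a probability measure $\omega^D_x$ on $\partial D$ such that
\begin{equation}\label{eq:green}
 \int L\phi\,dG^D_x=\int\phi\,d\omega^D_x-\phi(x),\qquad \phi\in C^2(\ol D).
\end{equation}
The measure $G^D_x$ increases with $D$. Since $L|x|^2=2$, its mass is at most $C$, and it equals $r^2/2$ when $D=B_r(x)$. Every $k$-convex function is a viscosity subsolution for $L$, so $\omega^\Omega_x$ is a Jensen measure for $x$. For the Monge--Amp\`ere equation this last observation appears in \cite{Wik}.

\begin{lemma}\label{lem:sqrt}
Let $0\le\phi\in C^2(\ol D)$ and $0\le g\in C^\infty(\ol D)$ satisfy $L\phi\le g$. Then
\[
 \int\sqrt\phi\,dG^D_x\le C\Bigl(\phi(x)+\int g\,dG^D_x\Bigr)^{1/2}.
\]
\end{lemma}

\begin{proof}
After adding to $\phi$ the Green potential of $g$ and a small constant, we may assume that $\phi>0$ and $g=0$. Choose $R$ so that $\zeta=R^2-|\cdot|^2$ is positive on $\ol\Omega$. The geometric mean is concave and increasing, so
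\[
 L\sqrt{\phi\zeta}\le\tfrac12\sqrt{\phi/\zeta}\;L\zeta\le-\sqrt\phi/R .
\]
Now apply \eqref{eq:green}.
\end{proof}

We fix the scales
\[
 \tau=T^{-2\theta},\qquad \eps=\tau e^{-T},\qquad \eta=e^{-T^2},
\]
and from now on $D=\{x\in\Omega:\dist(x,\partial\Omega)>2\tau\}$. The small exponent $\theta$ is chosen below. We take $T_0$ so large that $D$ is a smooth domain containing $K_2$, that $\tau\le\min\{r_0,\frac14\}$, and that $\eta^{1/(k-1)}\le\eps^2$. We write
\[
 X\lesssim Y\quad\text{if}\quad X\le C\tau^{-m}Y\ \text{ for some $m$ depending only on $n$.}
\]
For $x\in\ol D$ and $|y|\le\tau$ we have $|Dw(x+y)|\le C/\tau\lesssim1$, and we define
\[
 h(x,y)=A(x):D^2w(x+y)>0,\qquad E(x,y)=\bigl|A(x)^{1/2}\bigl(Dw(x+y)-Dw(x)\bigr)\bigr| .
\]
Let $h_r(x)$ and $E_r(x)$ be their averages over $y\in B_r$. Let $\chi_r$ be a standard radial mollifier supported in $B_r$.

\begin{lemma}\label{lem:basic}
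Suppose that $x_*\in K_1$ and $v(x_*)\le\eta$, and let $G=G^D_{x_*}$. Then $\int Lw\,dG^\Omega_{x_*}\le\eta$, and for $|y|\le\tau$,
\[
 \int h(\cdot,y)\,dG\lesssim|y|+\eta,\qquad \int E(\cdot,y)^2\,dG\lesssim(|y|+\eta)^2,\qquad \int a\,dG\lesssim\eps^2 .
\]
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:Lv} and \eqref{eq:green}. The function $\phi=w(\cdot+y)-w$ satisfies $|\phi|\lesssim|y|$ and
\[
 L\phi=h(\cdot,y)-Lw,\qquad L(\phi^2)=2\phi L\phi+2E(\cdot,y)^2 .
\]
Applying \eqref{eq:green} to $\phi$ gives the bound for $h$, and hence $\int|L\phi|\,dG\lesssim|y|+\eta$. Applying it to $\phi^2$ then gives the bound for $E$.

For the last bound we use, as in \cite{Lyu,JLZ}, that mollifications of $w$ are strict subsolutions. Let $M=D^2(w*\chi_\eta)(x)$. By concavity, $M\in\Gamma_k$ and $\sigma_k(M)\ge s^k$. So \eqref{eq:dual} gives
\[
 c|M|^{1-k}\le A(x):M\le Ch_\eta(x).
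\]
Putting one derivative on the mollifier, we also get $\sqrt a\,|M|\le|A^{1/2}M|\le CE_\eta/\eta$. Therefore
\[
 a\le\sqrt a\le C\,\eta^{-1}E_\eta\,h_\eta^{1/(k-1)} .
\]
Since $k\ge3$, H\"older's inequality yields $\int a\,dG\lesssim\eta^{1/(k-1)}\le\eps^2$.
\end{proof}

For $x\in\ol D$ and $y\in B_1$ put
\[
 I(x,y)=\int_\eps^\tau E(x,ry)\,\frac{dr}{r^2}.
\]
Since $\log(\tau/\eps)=T$, Lemma \ref{lem:basic} and Minkowski's inequality give
\begin{equation}\label{eq:crude}
 \int I(\cdot,y)^2\,dG\lesssim T^2 .
\end{equation}
The key step is to improve the exponent $2$.

\begin{lemma}\label{lem:gain}
Under the assumptions of Lemma \ref{lem:basic},
\[
 \int\Bigl(\int_{B_1}I(x,y)\,dy\Bigr)^2dG(x)\lesssim T^{9/5}.
\]
\end{lemma}

\begin{proof}
Let $\kappa=T^{-1/5}$ and
\[
 \Theta(x,y)=\int_0^\tau\frac{h(x,ry)}{\max\{r,\eps\}^2}\,dr .
\]
By Lemma \ref{lem:basic}, $\int\Theta(\cdot,y)\,dG\lesssim T$. We claim that
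\begin{equation}\label{eq:ray}
 I(x,y)\lesssim\kappa^{-2}\,\Theta(x,y)^{1/2}+\kappa^{-4}\,\frac{\sqrt{a(x)}}{\eps}
 \qquad\text{if }|y\cdot\nu(x)|>\kappa|y| .
\end{equation}

Fix such $x$ and $y$, and let $e=y/|y|$. For $0\le r\le\tau$ write
\[
 M=D^2w(x+ry),\quad b=b(M),\quad h=h(x,ry),\quad \Lambda=\kappa^{-2}(Me\cdot e+2b+h)>0 .
\]
Lemma \ref{lem:algebra} gives
\begin{equation}\label{eq:ray-alg}
 b+|A^{1/2}Me|\le C_1\bigl(\sqrt{\Lambda h}+\Lambda\sqrt a\bigr).
\end{equation}
If $8C_1\sqrt a\ge\kappa^2$, then \eqref{eq:ray} follows from $E\lesssim1$. Otherwise we insert the bound \eqref{eq:ray-alg} for $b$ into the definition of $\Lambda$. Young's inequality then gives
\begin{equation}\label{eq:Lambda}
 \Lambda\le2\kappa^{-2}Me\cdot e+C\kappa^{-4}h .
\end{equation}

Let $r_1=\min\{\tau,\Theta^{-1/2}\}$. Since $E\lesssim1$, the radii $r>r_1$ contribute $\lesssim\Theta^{1/2}$ to $I$. So we may assume that $r_1>\eps$. Then
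\[
 \int_0^{r_1}h\,dr\le r_1^2\,\Theta\le1,\qquad
 |y|\int_0^{r_1}Me\cdot e\,dr=\bigl(Dw(x+r_1y)-Dw(x)\bigr)\cdot e\lesssim1 .
\]
By \eqref{eq:Lambda}, $\int_0^{r_1}|y|\Lambda\,dr\lesssim\kappa^{-4}$. We now write $Dw(x+ry)-Dw(x)$ as an integral of $My$ and exchange the order of integration. With \eqref{eq:ray-alg} and the Cauchy--Schwarz inequality, this gives
\begin{align*}
 \int_\eps^{r_1}E(x,ry)\,\frac{dr}{r^2}
 &\le\int_0^{r_1}\frac{|y|\,|A^{1/2}Me|}{\max\{r,\eps\}}\,dr\\
 &\le C\,\Theta^{1/2}\Bigl(\int_0^{r_1}|y|\Lambda\,dr\Bigr)^{1/2}+C\,\frac{\sqrt a}{\eps}\int_0^{r_1}|y|\Lambda\,dr .
\end{align*}
This proves \eqref{eq:ray}.

For each $x$, the points $y\in B_1$ not covered by \eqref{eq:ray} form a set of measure at most $C\kappa$. On that set we use the Cauchy--Schwarz inequality in $y$ and then \eqref{eq:crude}. In total, the integral in the lemma is $\lesssim\kappa^{-4}T+\kappa^{-8}+\kappa T^2\le3T^{9/5}$.
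\end{proof}

\subsection{Proof of Proposition \ref{prop:flat}}

Let $\mu=\tau^2$. For $x\in\ol D$ and $|y|\le\frac12$ define the averaged blow-up
\[
 W(x,y)=\frac1T\int_\eps^\tau\!\!\int\frac{w(x+ry')-w(x)}{r}\,\chi_\mu(y-y')\,dy'\,\frac{dr}r .
\]
We will find a point where $W(x,\cdot)$ is almost convex. We then show that an approximate supporting plane at that point persists along the Green measure.

\textbf{Step 1:} Properties of $W$. The vector $D_yW(x,y)$ is an average of $Dw$ over $B_\tau(x)$. Using also $h\ge0$ and $\chi_\mu\lesssim1$, we have
\begin{gather}
 |D_yW|\le C/\tau,\qquad |W(x,0)|\le C\tau,\label{eq:W1}\\
 L_xW\ge-\frac{Lw}\eps,\qquad |A^{1/2}D_xW|\lesssim\frac1T\int_{B_1}I(x,y')\,dy' .\label{eq:W2}
\end{gather}
Put
\[
 \cE_0(x)=\max_{|y|\le1/2}b\bigl(D_y^2W(x,y)\bigr),\qquad
 \cE_1(x)=\max_{|y|\le1/2}\bigl|A^{1/2}\bigl(D_yW(x,y)-Dw(x)\bigr)\bigr| .
\]
If $b_r(x)$ denotes the average of $b(D^2w)$ over $B_r(x)$, then
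\[
 \cE_0\lesssim\frac1T\int_\eps^\tau b_r\,dr,\qquad \cE_1\lesssim\frac1T\int_\eps^\tau E_r\,\frac{dr}r .
\]
Apply Lemma \ref{lem:algebra} to $A(x)$ and $M=D^2w(x+y)$, with $e=\nu=\nu(x)$ and $\Lambda=3\tr M$. It gives $b(M)\le C\sqrt{h\tr M}+C\sqrt a\,\tr M$. By the divergence theorem, the average of $\Delta w$ over $B_r(x)$ is $\lesssim1/r$. Hence $b_r\lesssim(h_r/r)^{1/2}+\sqrt a/\eps$ for $\eps\le r\le\tau$. For every $G$ as in Lemma \ref{lem:basic} we conclude that
\begin{equation}\label{eq:W3}
 \int\cE_0\,dG\lesssim T^{-1},\qquad \int\cE_1^2\,dG\lesssim T^{-2}.
\end{equation}
Only finitely many exponents $m$ occur in this section, and none depends on $\theta$. We fix $\theta=\theta(n)$ so small that each bound $X\lesssim T^{-1/10}$ below implies $X\le C\tau^2$.

\textbf{Step 2:} Choice of the point. Let $x_0\in K$ satisfy $v(x_0)<\eta^2$. Lemma \ref{lem:sqrt} gives $\int\sqrt v\,dG^D_{x_0}\le C\eta$, and we have $G^D_{x_0}(K_1)\ge r_0^2/2$. By \eqref{eq:W3} and Chebyshev's inequality, there is $x_1\in K_1$ with
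\[
 v(x_1)\le C\eta^2\le\eta,\qquad \cE_0(x_1)\le C\tau^2 .
\]
Let $p=D_yW(x_1,0)$, so that $|p|\le C_0$. Taylor's formula and \eqref{eq:W1} give
\begin{equation}\label{eq:support}
 W(x_1,y)\ge p\cdot y-C\tau\qquad\text{for }|y|\le\tfrac12 .
\end{equation}
From now on $G=G^D_{x_1}$. Lemmas \ref{lem:basic} and \ref{lem:gain} apply to this measure.

\textbf{Step 3:} Persistence of \eqref{eq:support}. Let $Z(x,y)=\bigl(W(x_1,y)-W(x,y)\bigr)_+$. Then $Z\lesssim1$ and $Z(x_1,y)=0$, and by \eqref{eq:W2}
\[
 L_x(Z^4)\lesssim\frac{Lw}\eps+|A^{1/2}D_xW|^2 .
\]
By \eqref{eq:W2} and Lemmas \ref{lem:basic} and \ref{lem:gain}, the integral of the right side against $G$ is $\lesssim T^{-1/5}$. So Lemma \ref{lem:sqrt} gives $\int Z(\cdot,y)^2\,dG\lesssim T^{-1/10}$ for each $y$. Therefore
\[
 \cE_2(x):=\mu^{-n}\int_{B_{1/2}}Z(x,y)\,dy\qquad\text{satisfies}\qquad\int\cE_2^2\,dG\le C\tau^2 .
\]
For $|y|\le\frac14$, the value $W(x,y)$ differs from the average of $W(x,\cdot)$ over $B_\mu(y)$ by at most $C\tau$. With \eqref{eq:support} this yields
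\[
 W(x,y)\ge p\cdot y-C\tau-C\cE_2(x).
\]
On the other hand, let $y=A(x)^{1/2}\xi$ with $|\xi|\le\frac14$. Then \eqref{eq:W1} and the definition of $\cE_1$ give
\[
 W(x,y)\le Dw(x)\cdot y+C\tau+\cE_1(x).
\]
Comparing the two inequalities, we get $|A^{1/2}(Dw-p)|\le C(\tau+\cE_1+\cE_2)$ on $D$. Let $\ell(x)=w(x_1)+p\cdot(x-x_1)$ and $\tilde w=w-\ell$. We have shown that
\begin{equation}\label{eq:energy}
 \int|A^{1/2}D\tilde w|^2\,dG\le C\tau^2 .
\end{equation}
Since $|\tilde w|\le C$, $\tilde w(x_1)=0$ and $L(\tilde w^2)=2\tilde wLw+2|A^{1/2}D\tilde w|^2$, Lemma \ref{lem:sqrt} also gives $\int|\tilde w|\,dG\le C\tau$.

\textbf{Step 4:} Passage to $\partial\Omega$. Let $\ol G=G^\Omega_{x_1}$ and $\omega=\omega^\Omega_{x_1}$. By \eqref{eq:dual} we have $L\rho\ge c$, and by \eqref{eq:green}
\[
 \int L\rho\,d(\ol G-G)=-\int\rho\,d\omega^D_{x_1}\le C\tau .
\]
So the nonnegative measure $\ol G-G$ has mass at most $C\tau$. Applying \eqref{eq:green} to $\tilde w^2$ gives $\int|A^{1/2}D\tilde w|^2\,d\ol G\le C$. Together with Step 3, these bounds yield
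\[
 \int\bigl(|\tilde w|+|A^{1/2}D\tilde w|\bigr)\,d\ol G\le C\tau^{1/2}.
\]
Finally, for $g\in C^2(\ol\Omega)$,
\[
 \Bigl|\int g\tilde w\,d\omega\Bigr|
 =\Bigl|\int\bigl(g\,Lw+\tilde w\,Lg+2ADg\cdot D\tilde w\bigr)\,d\ol G\Bigr|
 \le C\tau^{1/2}\|g\|_{C^2(\ol\Omega)} .
\]
Since $\tau^{1/2}=T^{-\theta}$, the triple $(x_1,\omega,\ell)$ shows that $\psi$ is $CT^{-\theta}$-flat. \qed

\section{Measure estimates for perturbed data}\label{sec:measure}

In this section $3\le k\le n-1$. The restriction $k<n$ enters only through the following lemma.

\begin{lemma}\label{lem:support}
Every Jensen measure has infinite support.
\end{lemma}

\begin{proof}
Suppose that $\omega$ is a Jensen measure for $\bar x\in\Omega$ with finite support $F$. Testing with affine functions shows that $\bar x$ lies in the convex hull of $F$. Take a vertex of this hull as the origin. We can then choose orthonormal coordinates $x=(x_1,x')$ and $R>0$ so that $F$ lies in the cone $\mathcal C=\{|x'|\le Rx_1\}$. Note that $\bar x\in\mathcal C\setminus\{0\}$ and $\omega(\{0\})>0$.

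Let $\zeta=|x'|^2/x_1^2$ on $\{x_1>0\}$. On the axis, $D^2\zeta$ is nonnegative of rank $n-1\ge k$, so it lies in $\Gamma_k$. Off the axis, $D\zeta\neq0$ and the level sets of $\zeta$ are round cones. Thus the restriction $S$ of $D^2\zeta$ to $D\zeta^\perp$ is nonnegative of rank $n-2\ge k-1$. For $1\le j\le k$,
\[
 \sigma_j(D^2\zeta+\alpha D\zeta\otimes D\zeta)=\sigma_j(D^2\zeta)+\alpha|D\zeta|^2\sigma_{j-1}(S),
\]
which is positive for large $\alpha$. By compactness, there is one $\alpha>0$ for which $e^{\alpha\zeta}$ is admissible at all points of $\mathcal C\cap\{x_1=1\}$. For small $\beta>0$ the same holds for
\[
 \Phi=e^{\alpha\zeta}+\beta\log x_1 .
\]
Since $D^2\Phi$ is homogeneous, $\Phi$ is admissible near $\mathcal C\setminus\{0\}$.

Fix $t>0$, and consider the convex function $\Psi=j^2(|x'|-Rx_1)-j$ with $j$ large. We have $\Psi>\Phi(\cdot+2te_1)$ on $\ol\Omega\cap\partial(\mathcal C-te_1)$, and $\Psi<\Phi(\cdot+2te_1)$ on $\ol\Omega\cap\mathcal C$. Take the maximum of these two functions on $\mathcal C-te_1$, and $\Psi$ elsewhere. The resulting function is continuous on $\ol\Omega$ and $k$-convex in $\Omega$. Hence
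\[
 \Phi(\bar x+2te_1)\le\int\Phi(\cdot+2te_1)\,d\omega .
\]
As $t\to0$ the left side stays bounded and the right side tends to $-\infty$, a contradiction.
\end{proof}

Let $\mathcal J$ be the compact set of all Jensen measures for points of $K_1$. Let $J\ge1$ be an integer with $J^2\le N$.

\begin{lemma}\label{lem:finite}
Let $\cU'\subset\cO_N$ be compact and let $0<\delta\le1$. Let $\cS\subset\cU'\times\mathcal J$ be a compact set such that
\begin{equation}\label{eq:pair}
 \int\frac{R'-R}{Q'}\,d\omega\ge-\delta\qquad\text{for all }(R,Q,\omega),\,(R',Q',\omega')\in\cS .
\end{equation}
Then the projection $Y$ of $\cS$ to $\cU'$ has measure at most $C\delta^{J/3}$, where $C$ does not depend on $\cS$ or $\delta$.
\end{lemma}

\begin{proof}
Put $r=\delta^{1/3}$ and $\eps_0=1/(6J)$.

\textbf{Step 1:} Localization. Let $(R_0,Q_0,\omega_0)\in\cU'\times\mathcal J$. By Lemma \ref{lem:support}, the support of $\omega_0$ contains $J^2$ distinct points. By Lagrange interpolation, there is a subspace $V\subset\cP_N$ of dimension $J^2$ on which
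\[
 \langle S,S'\rangle=\int\frac{SS'}{Q_0^2}\,d\omega_0
\]
is an inner product. Denote its norm by $|\cdot|$. For $Q,Q'$ near $Q_0$ and $\omega$ near $\omega_0$,
\begin{equation}\label{eq:inner}
 \Bigl|\int\frac{SS'}{QQ'}\,d\omega-\langle S,S'\rangle\Bigr|\le\eps_0|S||S'|\qquad\text{for all }S,S'\in V .
\end{equation}
Cover $\cU'\times\mathcal J$ by finitely many compact neighborhoods of this kind. The cover does not depend on $\cS$ or $\delta$, so we may assume that $\cS$ lies in one of them. Split $V$ into orthogonal subspaces $V_1,\dots,V_J$, each of dimension $J$.

\textbf{Step 2:} Thin fibers. Let $Y_j$ be the set of $(R,Q)\in Y$ such that $(R,Q+H)\notin Y$ for all $H\in V_j$ with $|H|\ge r$. This is a relatively open subset of $Y$. It meets each translate of $\{0\}\times V_j$ in a set of diameter at most $r$. By Fubini's theorem, $Y_j$ has measure at most $Cr^J$.

\textbf{Step 3:} Thick fibers. The set $Y\setminus\bigcup_jY_j$ is the projection of the compact set of tuples $(R,Q,\omega,H_1,\dots,H_J)$ with
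\[
 (R,Q,\omega)\in\cS,\qquad H_j\in V_j,\qquad |H_j|\ge r,\qquad (R,Q+H_j)\in Y .
\]
Cover this set of tuples by at most $Cr^{-J}$ compact classes with the following property. For each class there are unit vectors $S_j\in V_j$ such that, for every $j$,
\begin{itemize}
\item[(i)] $H_j/|H_j|$ is within $\eps_0$ of $S_j$ throughout the class;
\item[(ii)] $\int S_j/Q\,d\omega$ varies by at most $\eps_0r$ over the class.
\end{itemize}

Take two tuples $(R,Q,\omega,H_1,\dots,H_J)$ and $(R',Q,\omega',H'_1,\dots,H'_J)$ in one class. Suppose that they have the same $Q$, and that $S=R'-R$ has the form $\sum_jc_jS_j$. By \eqref{eq:pair}, $\int S/Q\,d\omega'\le\delta$. Hence (ii) gives
\[
 \int\frac SQ\,d\omega\le\delta+\sqrt J\,\eps_0r|S| .
\]
Since $(R',Q+H'_j)\in Y$, \eqref{eq:pair} also gives $\int S/(Q+H_j')\,d\omega\ge-\delta$. Subtracting, we obtain
\[
 \int\frac{SH'_j}{Q(Q+H'_j)}\,d\omega\le2\delta+\sqrt J\,\eps_0r|S| .
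\]
By \eqref{eq:inner} and (i), the left side is at least $|H'_j|\,(c_j-2\eps_0|S|)$. As $|H'_j|\ge r$, it follows that
\[
 c_j\le\frac{2\delta}r+3\sqrt J\,\eps_0|S| .
\]
Exchanging the two tuples gives the same bound for $-c_j$. Since $|S|\le\sqrt J\max_j|c_j|$ and $3J\eps_0=\frac12$, we conclude that $|S|\le4\sqrt J\,\delta/r$.

By Fubini's theorem along $\operatorname{span}(S_1,\dots,S_J)\times\{0\}$, each class projects to a set of measure at most $C(\delta/r)^J$. So the measure of $Y$ is at most $Cr^J+Cr^{-J}(\delta/r)^J=C\delta^{J/3}$.
\end{proof}

\begin{proposition}\label{prop:measure}
Let $\cU\subset\cO_N$ be compact. Let $\varphi\in C(\partial\Omega)$ be such that $|\psi_{P,Q}|\le M_0$ for all $(P,Q)\in\cU$. Then for $0<\delta\le1$,
\[
 \bigl|\{(P,Q)\in\cU:\ \psi_{P,Q}\text{ is $\delta$-flat}\}\bigr|\le C\delta^{J/3-2n-1},
\]
where $C$ does not depend on $\varphi$ or $\delta$.
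\end{proposition}

\begin{proof}
We may assume that $\delta$ is small. The pairs $(x,\ell)$ in \eqref{eq:flat} range over a bounded subset of $\R^{2n+1}$. Cover it by $C\delta^{-2n-1}$ closed cubes of side $\delta$. Fix one cube, and let $\ell_0$ be the affine function at its center. Let $\cS$ be the set of triples
\[
 (R,Q,\omega),\qquad R=P-\ell_0Q\in\cP_{N+1},
\]
such that $(P,Q)\in\cU$, and $\psi_{P,Q}$ is $\delta$-flat with the measure $\omega$ and some pair $(x,\ell)$ in the cube. This set is compact. It lies in $\cU'\times\mathcal J$ for a compact set $\cU'\subset\cO_N$ that is independent of $\varphi$, $\delta$ and the cube. Note that
\[
 \psi_{P,Q}-\ell_0=\frac{\varphi+R}{Q}.
\]

Take two triples in $\cS$, with associated pairs $(x,\ell)$ and $(x',\ell')$. Let $w'$ be the solution $w_\psi$ for $\psi=\psi_{P',Q'}$. The function $w'-\ell_0$ is $k$-convex and uniformly Lipschitz on $K_1$, and it is at least $-C\delta$ at $x'$. Since $\omega$ is a Jensen measure for $x$,
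\[
 \int\frac{\varphi+R'}{Q'}\,d\omega\ge w'(x)-\ell_0(x)\ge-C\delta .
\]
On the other hand, \eqref{eq:flat} with $g=Q/Q'$ gives
\[
 \Bigl|\int\frac{\varphi+R}{Q'}\,d\omega\Bigr|\le C\delta .
\]
When we subtract, $\varphi$ cancels, and we obtain \eqref{eq:pair} with $C\delta$ in place of $\delta$. The map $(P,Q)\mapsto(R,Q)$ preserves Lebesgue measure. So by Lemma \ref{lem:finite}, each cube contributes at most $C\delta^{J/3}$.
\end{proof}

\section{Interior \texorpdfstring{$C^2$}{C2} regularity}\label{sec:regularity}

\subsection{Approximation and the Pogorelov estimate}

We use the estimate of Chou and Wang \cite[Theorem 4.1]{CW} in the following form. Let $u$ and $\bar u$ be smooth and admissible on the closure of a bounded open set $U$. Suppose that $\sigma_k(D^2u)=f$, that $\bar u>u$ in $U$, and that $\bar u=u$ on $\partial U$. Then
\begin{equation}\label{eq:CW}
 (\bar u-u)^4|D^2u|\le C\quad\text{in }U,
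\end{equation}
where $C$ depends only on $n$, $k$ and upper bounds for $1/f$, $\|f\|_{C^{1,1}}$, $|Du|+|D\bar u|$ and $\operatorname{diam}U$.

\begin{lemma}\label{lem:pogorelov}
Let $u$ solve \eqref{eq:main} with $\psi\in C(\partial\Omega)$, $|\psi|\le M_0$, $f\in C^{1,1}(\ol\Omega)$ and $f\ge(2s)^k$. Suppose that $\gamma=\min_Kv_\psi>0$. Then $u$ is $C^{2,\alpha}$ near $K$ for some $\alpha>0$. If $f\equiv1$ and $s=\frac12$, then
\[
 \sup_K|D^2u|\le C(n,k,\Omega,M_0)\,\gamma^{-12}.
\]
\end{lemma}

\begin{proof}
Approximate $\psi$ and $f$ uniformly by smooth $\psi_j$ and $f_j\ge(2s)^k$, with $f_j$ bounded in $C^{1,1}$. Let $u_j$ be the corresponding solutions, and let $w_j=w_{\psi_j}$. By \eqref{eq:stability}, $w_j-u_j\le C|\rho|$. So the set
\[
 U_j=\{w_j-\gamma/4>u_j\}
\]
has distance at least $c\gamma$ from $\partial\Omega$, and $Du_j$ and $Dw_j$ are uniformly bounded on it. By comparison, $w-u\ge v$. Hence for large $j$ we have $w_j-\gamma/4-u_j\ge\gamma/4$ on the neighborhood $\{v>3\gamma/4\}$ of $K$. Now \eqref{eq:CW} with $\bar u=w_j-\gamma/4$ bounds $D^2u_j$ on this neighborhood. The Evans--Krylov theorem gives uniform local $C^{2,\alpha}$ bounds there, and these pass to $u$.

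If $f\equiv1$, we take $f_j\equiv1$. By \eqref{eq:gradient}, $|Du_j|+|Dw_j|\le C/\gamma$ on $U_j$. Apply \eqref{eq:CW} on $\gamma U_j$ to $\gamma^2u_j(x/\gamma)$ and $\gamma^2\bar u(x/\gamma)$. Their gradients are bounded by $C$, and their difference is at least $\gamma^3/4$ on $\gamma K$. This gives the stated bound.
\end{proof}

\subsection{Proofs of the main results}

Put $J=\lfloor\sqrt N\rfloor$ and $d=J/3-2n-1$. If $N\ge(6n+4)^2$, then $d\ge\frac13$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mathcal Z$ be the set of $(P,Q)$ such that, for some $s\in\{2^{-j}:j\ge1\}$, the function $v_{\psi_{P,Q}}$ vanishes at some point of $\Omega$. If $(P,Q)\notin\mathcal Z$, choose such an $s$ with $(2s)^k\le\min f$. Lemma \ref{lem:pogorelov} applies to every compact $K\subset\Omega$, so $u_{P,Q}\in C^2(\Omega)$. Schauder theory gives smoothness when $f$ is smooth.

The set $\mathcal Z$ is a countable union of compact sets
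\[
 \mathcal Z_0=\{(P,Q)\in\cU_0:\ \min\nolimits_Kv_{\psi_{P,Q}}=0\},
\]
each with $s$, $K$ and a compact set $\cU_0\subset\cO_N$ fixed. Let $\cU\subset\cO_N$ be a compact neighborhood of $\cU_0$, and choose $M_0$ so that $|\psi_{P,Q}|\le M_0$ on $\cU$. By Proposition \ref{prop:flat}, the data with parameters in $\mathcal Z_0$ are $\delta$-flat for every $\delta>0$. Hence, for small $\delta$, the data with parameters within distance $\delta$ of $\mathcal Z_0$ are $C\delta$-flat. By Proposition \ref{prop:measure}, the $\delta$-neighborhood of $\mathcal Z_0$ has measure at most $C\delta^d$. So $\mathcal Z_0$, and therefore $\mathcal Z$, has Hausdorff codimension at least $d>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:estimate}]
Take $s=\frac12$, and let $\gamma(P,Q)=\min_Kv_{\psi_{P,Q}}$. Propositions \ref{prop:flat} and \ref{prop:measure} give
\[
 \bigl|\{(P,Q)\in\cU:\ \gamma(P,Q)<e^{-2T^2}\}\bigr|\le CT^{-\theta d}
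\]
for all large $T$. Outside this set, Lemma \ref{lem:pogorelov} gives $\log(2+\sup_K|D^2u_{P,Q}|)\le CT^2$. All constants depend on $\varphi$ only through $M_0$. It remains to choose $N_0$ so large that $\theta d>2q$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:baire}]
For fixed $s=2^{-j}$ and $K$, the set $\{\psi\in X:\min_Kv_\psi>0\}$ is open by \eqref{eq:stability}. Intersect these sets over all $j$ and over an exhaustion of $\Omega$. By Lemma \ref{lem:pogorelov}, the data in the resulting $G_\delta$ set have smooth solutions. This set is dense. Indeed, for each $\varphi\in X$ it contains $\psi_{P,Q}$ whenever $(P,Q)\notin\mathcal Z$, and $\psi_{P,Q}\to\varphi$ in $X$ as $(P,Q)\to(0,1)$.
\end{proof}

\subsection{Sharpness}

Let $\Omega=B_1$ and $f\equiv1$, and write $x=(y,z)\in\R^{k-1}\times\R^{n-k+1}$. The following examples use subsolutions of the type found in \cite{Pog,Ur90}.

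\begin{proposition}\label{prop:example}
Let $3\le k\le n$ and $\varphi=C_*|y|$, where $C_*=C_*(n,k)$ is large.
\begin{itemize}
\item[(a)] If $k=n$, then no $\psi$ sufficiently close to $\varphi$ in $C^{0,1}(\partial B_1)$ gives a solution that is $C^2$ near the origin.
\item[(b)] Let $k<n$, and fix $N$ and $q$. If $t>0$ is small, $(P,Q)$ is within distance $t$ of $(0,1)$, and $u_{P,Q}\in C^2(B_1)$, then $\sup_{B_{1/2}}|D^2u_{P,Q}|\ge t^{-q}$.
\end{itemize}
\end{proposition}

Since $q$ is arbitrary, (b) shows that no positive power of $\sup_{B_{1/2}}|D^2u_{P,Q}|$ is integrable near $(0,1)$.

\begin{proof}
For $1<\beta<2$ and $0<\eps\le1$, put
\[
 \varrho=(|y|^2+\eps^2)^{1/2},\qquad U_{\beta,\eps}=\varrho^\beta\Bigl(1+\frac{\beta-1}{32}|z|^2\Bigr).
\]
In $B_1$ we have $D_y^2U_{\beta,\eps}\ge(\beta-1)\varrho^{\beta-2}I$ and $D_z^2U_{\beta,\eps}=\frac{\beta-1}{16}\varrho^\beta I$. The mixed block has norm at most $\frac{\beta-1}8\varrho^{\beta-1}$. Hence
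\begin{equation}\label{eq:U}
 D^2U_{\beta,\eps}\ge c_\beta\diag\bigl(\varrho^{\beta-2}I_{k-1},\ \varrho^\beta I_{n-k+1}\bigr),\qquad U_{\beta,\eps}\le2|y|+2\eps^\beta .
\end{equation}
Take $\beta=2-2/k$, multiply by a constant, and let $\eps\to0$. This gives a subsolution $U_0$ of $\sigma_k=1$ with $0\le U_0\le C_2|y|$. We set $C_*=2C_2+6$.

(a) Let $H(z)$ be the affine function that equals $\psi$ at the two points of $\partial B_1\cap\{y=0\}$. If $\psi$ is close to $\varphi$ in $C^{0,1}$, then $\psi\ge H+(C_*-1)|y|$ on $\partial B_1$. So the solution satisfies $u\ge H+U_0$. By convexity, $u(0,z)\le H(z)$. Thus $u$ is affine on the segment $\{y=0\}$, which is impossible at a point near which $u$ is a $C^2$ solution.

(b) Let $H(z)$ be the harmonic function on $\{|z|<1\}$ with boundary values $(P/Q)(0,z)$. Then $\|H\|_{C^2}\le Ct$. On $\partial B_1$ we have $1-|z|\le|y|$, so $|P/Q-H|\le Ct|y|$ there. For small $t$ it follows that $\psi_{P,Q}\ge H+(C_2+2)|y|$.

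Fix $\beta\in(1,2)$, and let $M$ be the diagonal matrix on the right of \eqref{eq:U}. Its first $k-1$ entries equal $\Lambda=c_\beta\varrho^{\beta-2}\ge c_\beta/2$. Since $\Delta H=0$, the polynomial $\sigma_k(M+\vartheta D^2H)$ has no term linear in $\vartheta$. So for $0\le\vartheta\le1$,
\[
 \sigma_k(M+\vartheta D^2H)\ge\Lambda^{k-2}\bigl(c_\beta^2\,\eps^{2\beta-2}-C_\beta t^2\bigr).
\]
This is positive if $\eps^{\beta-1}=C'_\beta t$ with $C'_\beta$ large. Then $H+U_{\beta,\eps}$ is admissible, and the comparison principle gives
\[
 u_{P,Q}\ge U_0+H+U_{\beta,\eps}-2\eps^\beta .
\]

Let $g(z)=u_{P,Q}(0,z)-H(z)$ and $m=\sup_{B_{1/2}}|D^2u_{P,Q}|$. Then $g(0)\ge-\eps^\beta$, and $g=0$ on $\{|z|=1\}$. The normalized projection onto the $z$-space belongs to $\cA$. So by \eqref{eq:dual}, $g$ is subharmonic, and $\Delta g\ge cm^{1-k}$ for $|z|<\frac12$. The maximum principle now gives
\[
 m^{1-k}\le C\eps^\beta=C_\beta\,t^{\beta/(\beta-1)} .
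\]
Choosing $\beta$ close to $1$ proves (b).
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:algebra}}\label{app}

For a vector $\lambda$ of eigenvalues, $(\lambda|i)$ and $(\lambda|ij)$ denote the vectors with the indicated entries removed. We put $d_i=\sigma_{k-1}(\lambda|i)$; these are the eigenvalues of $D\sigma_k$. Constants depend only on $n$. Recall that $\sigma_j(\lambda)=\sigma_j(\lambda|i)+\lambda_i\sigma_{j-1}(\lambda|i)$. Recall also that $0<\sigma_j(\lambda|i)\le n\sigma_j(\lambda)$ when $\lambda\in\Gamma_{j+1}$.

\subsection{Preliminary inequalities}

Let $\lambda\in\Gamma_j$ have at most $n$ entries, and suppose that its smallest entry is $\lambda_l=-b<0$. For $1\le i\le j-1$,
\begin{equation}\label{eq:A1}
 b\,\sigma_{i-1}(\lambda)\le b\,\sigma_{i-1}(\lambda|l)\le\sigma_i(\lambda|l)\le n\,\sigma_i(\lambda).
\end{equation}
Expanding $\sigma_{j+1}(\lambda+(b,\dots,b))\ge0$ and using \eqref{eq:A1}, we get
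\begin{equation}\label{eq:A2}
 -\sigma_{j+1}(\lambda)\le Cb\,\sigma_j(\lambda)+Cb^2\sigma_{j-1}(\lambda).
\end{equation}
The right side increases with $b$, and the left side is nonpositive if $\lambda$ has no negative entry. So \eqref{eq:A2} holds for all $\lambda\in\Gamma_j$ and all $b\ge0$ with $\min_i\lambda_i\ge-b$.

\begin{lemma}
Let $\lambda\in\Gamma_k$ and $b>0$. If $\min_i\lambda_i\ge-b$, then for every $i$
\begin{equation}\label{eq:A3}
 d_i\lambda_i^2\le2(\lambda_i+b)\,\sigma_k+Cb^2\sigma_{k-1}.
\end{equation}
If $\min_i\lambda_i=-b$, then for every $i$ we also have
\begin{equation}\label{eq:A4}
 d_i\ge\frac{c\,b^2\sigma_{k-1}}{(\lambda_i+2b)^2},\qquad \sigma_{k-2}(\lambda|i)\le\frac{C\sigma_{k-1}}{\lambda_i+2b}.
\end{equation}
\end{lemma}

\begin{proof}
We use repeatedly that
\begin{equation}\label{eq:A5}
 \lambda_i\,\sigma_{k-2}(\lambda|i)=\sigma_{k-1}-d_i\le\sigma_{k-1}.
\end{equation}
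Inequality \eqref{eq:A3} is clear if $\lambda_i\le0$. If $\lambda_i>0$, apply \eqref{eq:A2} to $(\lambda|i)\in\Gamma_{k-1}$ to get
\[
 \lambda_id_i=\sigma_k-\sigma_k(\lambda|i)\le\sigma_k+Cb\,d_i+Cb^2\sigma_{k-2}(\lambda|i).
\]
Multiply by $\lambda_i$. Then \eqref{eq:A5} and Young's inequality give \eqref{eq:A3}.

Now let $\lambda_n=-b$ be the smallest entry. By \eqref{eq:A1}, $b\,\sigma_{k-2}(\lambda|i)\le C\sigma_{k-1}$. Together with \eqref{eq:A5}, this gives the second bound in \eqref{eq:A4}. If $\lambda_i\le0$, the first bound holds because $d_i\ge\sigma_{k-1}$.

Let $\lambda_i>0$, and put $s_j=\sigma_j(\lambda|in)$. Then $s_{k-3}$ and $s_{k-2}$ are positive, and
\[
 0<d_i=s_{k-1}-b\,s_{k-2},\qquad 0<\sigma_k=\lambda_id_i+s_k-b\,s_{k-1}.
\]
Newton's inequality $s_ks_{k-2}\le\frac{k-1}ks_{k-1}^2$ gives
\[
 \lambda_id_i\ge s_{k-1}\Bigl(b-\frac{k-1}k\,\frac{s_{k-1}}{s_{k-2}}\Bigr).
\]
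If $2kd_i\le b\,s_{k-2}$, then $b<s_{k-1}/s_{k-2}\le(1+\frac1{2k})b$, and so $2k\lambda_id_i\ge b^2s_{k-2}$. In either case,
\[
 b^2\sigma_{k-2}(\lambda|i)\le b^2s_{k-2}\le2k(\lambda_i+b)\,d_i .
\]
Inserting this into $\sigma_{k-1}=d_i+\lambda_i\sigma_{k-2}(\lambda|i)$ gives the first bound in \eqref{eq:A4}.
\end{proof}

\subsection{Completion of the proof}

Let $b=b(M)$. If $b=0$, the lemma is the Cauchy--Schwarz inequality noted before its statement. So let $b>0$, and put
\[
 \beta=(M+2bI)^{-1}\nu\cdot\nu,\qquad M'=M+\Lambda\,\nu\otimes\nu\in\Gamma_k .
\]
The hypothesis forces $e\cdot\nu\ne0$. Since $(e\cdot\nu)^2\le\beta\,(Me\cdot e+2b)$, it also gives $\Lambda\beta\ge1$. By \eqref{eq:A4} and the inequality $|(M+2bI)^{-1}\nu|\ge\beta$,
\begin{align*}
 \sigma_k(M')&=\sigma_k(M)+\Lambda\,D\sigma_k(M)\nu\cdot\nu\ge c\,\Lambda\beta^2b^2\,\sigma_{k-1}(M),\\
 \sigma_{k-1}(M')&=\sigma_{k-1}(M)+\Lambda\,D\sigma_{k-1}(M)\nu\cdot\nu\le C\Lambda\beta\,\sigma_{k-1}(M).
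\end{align*}
Therefore
\begin{equation}\label{eq:A6}
 b^2\sigma_{k-1}(M')\le C\Lambda\,\sigma_k(M').
\end{equation}
The second inequality in \eqref{eq:dual}, applied to $M'$, now gives $b^2\le C\Lambda\,(A:M')$.

Let $F=D\sigma_k(M')$. We have $M'\ge-bI$ and $M'e\cdot e+b\le2\Lambda$. So \eqref{eq:A3} and \eqref{eq:A6} yield
\[
 |F^{1/2}M'e|^2\le C\Lambda\,\sigma_k(M').
\]
Moreover, $\Lambda\,F\nu\cdot\nu=\sigma_k(M')-\sigma_k(M)\le\sigma_k(M')$. Since $Me=M'e-\Lambda(e\cdot\nu)\nu$, it follows that $|F^{1/2}Me|^2\le C\Lambda\,\sigma_k(M')$. The first inequality in \eqref{eq:dual}, applied to $M'$, then gives $|A^{1/2}Me|^2\le C\Lambda\,(A:M')$. As $A:M'=A:M+\Lambda\,A\nu\cdot\nu$, the lemma is proved. \qed

\end{document}
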